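\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}

\title{High-accuracy sampling without log-concavity or reversibility:\\ the optimal number of drift evaluations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a stochastic differential equation in $\R^d$ with additive noise and a Lipschitz drift, which need not be a gradient. We show that its law at a fixed time can be sampled to total variation error $\varepsilon$ with $d^{1/3}\operatorname{polylog}(d/\varepsilon)$ evaluations of the drift on average. If the drift is contractive at infinity, the same holds for the invariant measure, also in the $L^2$ Wasserstein distance. The exponent $1/3$ is optimal for both problems in total variation. The algorithm turns unbiased estimators of the integrated drift into Gaussian samples with the correct mean. Its cost is controlled by a new linearisation estimate, which gives an antithetic multi-level estimator a higher strong order without smoothness of the drift.
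\end{abstract}

\section{Introduction}

We ask how many evaluations of $b:\R^d\to\R^d$ are needed to sample from the solution of
\begin{equation}\label{sde}
dX_t=b(X_t)\,dt+dW_t,\qquad X_0=x,
\end{equation}
or from its invariant measure $\pi$. An \emph{algorithm} may use random numbers and evaluate $b$ at adaptively chosen points. Its \emph{cost} is the expected number of evaluations. We write $\mathrm{TV}$ for the total variation distance and $W_1,W_2$ for the Wasserstein distances.

\begin{assumption}\label{as}
There are constants $L,K>0$ and $\mathcal R\ge0$ such that
\begin{enumerate}
\item[i)] $|b(z)-b(z')|\le L|z-z'|$ for all $z,z'$;
\item[ii)] $\langle z-z',b(z)-b(z')\rangle\le-K|z-z'|^2$ whenever $|z-z'|>\mathcal R$.
\end{enumerate}
\end{assumption}

Under these assumptions Majka, Mijatovi\'c and Szpruch \cite{MMS} proved that the Euler scheme reaches accuracy $\varepsilon$ after about $d/\varepsilon^2$ steps in $W_1$ and $d^2/\varepsilon^4$ steps in $W_2$. They left the question of sharpness open. Better discretisation bounds have since been found, mainly for gradient drifts \cite{SL,HBE,PW,CCLZ}, but they remain polynomial in $1/\varepsilon$.

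When $b$ is a gradient, $\pi$ has an explicit density, and one can correct the bias or replace \eqref{sde} by faster dynamics. For well-conditioned log-concave targets, Chen, Chewi, Rakhlin and Zhang \cite{CCRZ} obtain the cost $d^{1/3}\operatorname{polylog}(d/\varepsilon)$ from the underdamped diffusion, and name the simulation of general SDEs as a future direction. The cost in the gradient case is now known to be $(d/\varepsilon)^{o(1)}$ \cite{OAI,Guo}. For a general drift no density is available. The exact simulation method of \cite{BR} also needs a gradient, and its extension to general drifts in \cite{BZ} has infinite expected running time.

Our main results need neither a gradient structure nor any smoothness beyond i).

\begin{theorem}\label{thmInv}
Let Assumptions \ref{as} hold, $\varepsilon\in(0,1/4)$ and $D_0=d+|b(0)|^2$. There is an algorithm whose output is within $\varepsilon$ of $\pi$ in both $\mathrm{TV}$ and $W_2$, and whose cost is at most
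\begin{equation}\label{cost}
C\,D_0^{1/3}\log^{c}(D_0/\varepsilon).
\end{equation}
Here $c$ is an absolute constant and $C$ depends only on $L,K,\mathcal R$.
\end{theorem}

\begin{theorem}\label{thmFin}
Let $b$ be $L$-Lipschitz, $T>0$, $\varepsilon\in(0,1/4)$ and $D_0=d+|b(x)|^2$. The law of $X_T$ can be sampled to $\mathrm{TV}$ error $\varepsilon$ at the cost \eqref{cost}, with $C$ depending only on $L,T$.
\end{theorem}

The power of the dimension cannot be lowered.

\begin{theorem}\label{thmLow}
There is $c>0$ such that, for all large $d$, each of the following tasks has worst-case cost at least $cd^{1/3}$:
\begin{enumerate}
\item[a)] sampling $X_1$ from $x=0$ to $\mathrm{TV}$ error $1/2$, for all $1$-Lipschitz $b$ with $b(0)=0$;
\item[b)] sampling $\pi$ to $\mathrm{TV}$ error $1/d$, for all $b$ with $|b(0)|^2\le d$ satisfying Assumptions \ref{as} with $L=1$, $K=1/4$, $\mathcal R=0$.
\end{enumerate}
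\end{theorem}

Thus the complexity of high-accuracy sampling under Assumptions \ref{as} is $d^{1/3}$ up to logarithms.

\begin{remark}
We use several known ideas: randomised quadrature for SDEs \cite{KW,SL}, antithetic multi-level differences \cite{GS}, and random selection of levels \cite{RG}. Poisson product identities are standard in exact simulation \cite{BPRF} and underlie the samplers of \cite{CCDR,CCRZ}. Subtracting an estimated covariance from the injected noise appears in \cite{VZT}. The dyadic arguments of Section \ref{secLin} are in the spirit of regularisation by noise and stochastic sewing \cite{Dav,Le}. The main new ingredients are Lemma \ref{lemGauss} and Theorem \ref{thmLin}.
\end{remark}

\section{The algorithm and its cost}

\subsection{Motivation}

With step $h$, a randomised scheme makes a centred error of size $\sqrt d\,h^{3/2}$ per step. For $h=d^{-1/3}$ each error is of order one, while their sum is of order $d^{1/6}$. Importance weights cannot correct so large a displacement. However, the individual errors point in nearly orthogonal directions, so one Gaussian vector can absorb all of them. This is the content of Lemma \ref{lemGauss}.

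The difficulty is that the errors are fed back through a drift which is only Lipschitz. We show that this feedback is linear up to a remainder of size $\sqrt d\,h^{3/2}$, the size of a single step's error. The linear part splits into many cheap pieces. The remainder is expensive to estimate, but so small that few samples are needed.

\subsection{From unbiased estimators to Gaussian samples}

Let $\varphi$ denote the standard Gaussian density in any dimension. Fix $A\ge1$ and a finite measure $\nu$ on $\R^d$ of total mass $|\nu|$. Let $g_1,g_2,\dots$ arrive during the time interval $[0,1]$ as a Poisson process of intensity $dt\,\nu(dg)$. Stop collecting points as soon as $\Sigma=\sum_jg_jg_j^\top$ has operator norm above $1/(4A^2)$, and set
\begin{equation}\label{gauss}
\Gamma=A\sum_j\zeta_jg_j+(\mathrm{Id}-A^2\Sigma)^{1/2}\xi .
\end{equation}
Here $\xi\sim N(0,\mathrm{Id})$, the scalars $\zeta_j$ have density proportional to $(1+z/A)_+\varphi(z)$, and all are independent.

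\begin{lemma}\label{lemGauss}
Suppose that $|g|\le1/(2A^2)$ $\nu$-a.e.\ and $\int gg^\top d\nu\preceq \mathrm{Id}/(32A^2)$. Let $m=\int g\,d\nu$. Then
\[
\mathrm{TV}\big(\operatorname{Law}(\Gamma),N(m,\mathrm{Id})\big)\le Cd(1+|\nu|)e^{-A^2/2}.
\]
\end{lemma}

\begin{proof}
Put $\eta=e^{-A^2/2}$. We may assume $|\nu|\eta\le1$. Let $\tau$ be the stopping time and $J$ the total number of Poisson points. Always $A^2\Sigma\preceq\mathrm{Id}/2$.

The matrix Chernoff bound \cite{Tro} says that a sum of independent positive semidefinite matrices of norm at most $R$, whose mean has norm at most $u\le t$, has norm above $t$ with probability at most $d(eu/t)^{t/R}$. It extends to Poisson sums by binomial approximation and gives $\mathbb P(\tau\le1)\le d\eta^2$.

Let $\rho_t=\prod_j(1-g_j\cdot\nabla)\varphi$, the product being over the points collected by time $t$. Since $\varphi-\varphi'/A=(1+z/A)\varphi$, this is the signed density obtained from \eqref{gauss} by giving each $\zeta_j$ the signed density $(1+z/A)\varphi(z)$. The latter is within $2\eta$ in $L^1$ of the true density of $\zeta_j$. Hence $\E\rho_1$ is within $\E(1+2\eta)^J-1\le C|\nu|\eta$ in $L^1$ of the density of $\Gamma$. Differentiating the Gaussian factor gives $\|m\cdot\nabla\rho_t\|_{L^1}\le2|m|(1+2\eta)^J$. Finally, the compensation formula yields
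\[
\partial_t\E\rho_t=-m\cdot\nabla\E\rho_t+\E\big[\mathbf 1_{\{\tau\le t\}}\,m\cdot\nabla\rho_t\big].
\]
Translations preserve the $L^1$ norm, so $\|\E\rho_1-\varphi(\cdot-m)\|_{L^1}\le C|m|\,\mathbb P(\tau\le1)^{1/2}$. As $|m|^2\le|\nu|$, the claim follows.
\end{proof}

\subsection{Reduction to integrals along a fixed path}

Both upper bounds follow from the next statement, in which $C_0$ is a large absolute constant.

\begin{theorem}\label{thmUnit}
Let $n\ge2$ be a power of two, $D=n^3\ge d$, and $p\ge C_0\log D$ an integer. Let $b_0$ be $L$-Lipschitz with $L\le p^{-C_0}$, and let $|b_0(x)|^2\le D$. Then the law at time $1$ of the SDE with drift $b_0$, started at $x$, can be sampled to $\mathrm{TV}$ error $2^{-p/4}$ at cost $np^{C}$.
\end{theorem}

We work under its hypotheses until the end of Section \ref{secLin}, and in the Appendix. Let $\varrho=8^{-p}$ and $b=b_0*N(0,\varrho^2\mathrm{Id})$. Then $b$ is smooth and $L$-Lipschitz, $|b-b_0|\le\varrho\sqrt d$, and $\nabla b$ is $\varrho^{-1}$-Lipschitz in operator norm. By Girsanov's theorem, replacing $b_0$ by $b$ changes the target by at most $\varrho\sqrt d$. So let $X$ solve \eqref{sde} with drift $b$. The algorithm will evaluate only $b_0$.

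\paragraph{Notation.} We write $a\lesssim a'$ for $a\le p^Ca'$, where $C$ is absolute and does not depend on $C_0$. For a random vector or matrix, $\|Z\|$ is the $L^p$ norm of its Euclidean or operator norm, and $\|Z\|_F$ is the $L^p$ norm of its Frobenius norm. All estimates hold equally with $p$ replaced by a fixed multiple of $p$ in these norms, so we use H\"older's inequality freely. Increments are written $Z_{s,t}=Z_t-Z_s$, and $Z_I$ for an interval $I$. The symbol $\E_W$ denotes conditional expectation given $W$.

\medskip
Put $t_k=1-2^{-k}$ for $0\le k\le p$, $t_{p+1}=1$, and $I_k=[t_k,t_{k+1})$. For $t\in I_k$ define
\[
\alpha_t=\frac{t-t_k}{|I_k|},\qquad B_t=W_{t_k,t}-\alpha_tW_{I_k},\qquad y_k=X_{t_k}+W_{I_k},
\]
with $y_{-1}=x$ and $I_{-1}=\emptyset$. The Brownian bridges $B$ are independent of the increments $W_{I_k}$. Hence, given $B,y_0,\dots,y_{k-1}$,
\begin{equation}\label{stage}
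y_k\sim N\big(y_{k-1}+S,\ |I_k|\,\mathrm{Id}\big),\qquad S=\int_{I_{k-1}}b(X_s)\,ds .
\end{equation}
The algorithm generates $y_0,\dots,y_p$ in turn and outputs $y_p$. It samples $B$ at finitely many times, as these are needed.

For $t\in I_k$ let $\kappa(t,s)$ equal $1$ if $t_k\le s<t$, equal $1-\alpha_t$ if $s\in I_{k-1}$, and vanish otherwise. Then
\begin{equation}\label{volterra}
X_t=G_t+\int\kappa(t,s)b(X_s)\,ds,\qquad G_t=(1-\alpha_t)y_{k-1}+\alpha_ty_k+B_t .
\end{equation}
At stage $k$ the path $G$ is available on $[0,t_k]$, and it determines $S$. Fix a stage $k\ge1$ and write $I=I_{k-1}$ and $\sigma^2=|I|\le2|I_k|$.

\subsection{The estimators}

For $N$ a power of two, split every $I_i$ into $N$ equal \emph{cells}. In the $j$th cell, of length $h_j\le1/N$, choose a uniform \emph{node} $\tau_j$, independently of everything else. We call $\mu=\sum_jh_j\delta_{\tau_j}$ a \emph{rule of level $N$}.

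Let $\hat X_t=G_t+\int\kappa(t,s)\hat b_s\,ds$ be the Euler approximation of \eqref{volterra}. Here $\hat b_s=b_0(\hat X_{\underline s})$, and $\underline s$ is the left end of the level-$n$ cell containing $s$. Put $r_s=b_0(\hat X_s)-\hat b_s$.

\paragraph{Nonlinear estimators.} For a rule $\mu$ of level $N\ge n$ define, recursively at its nodes,
\[
X^N_t=\hat X_t+\int\kappa(t,s)\big(b_0(X^N_s)-\hat b_s\big)\mu(ds),\qquad S^N=\int_Ib_0(X^N_s)\,\mu(ds).
\]
A rule of level $2N$ has two nodes in each cell of level $N$. Separating them by independent fair coins gives two rules of level $N$, with estimators $S^{N,1}$ and $S^{N,2}$. The antithetic difference is
\[
\Delta^N=S^{2N}-\tfrac12\big(S^{N,1}+S^{N,2}\big).
\]

\paragraph{Linear estimators.} For $v\ne0$, with $\eta=\varrho^2/|v|$ and a fresh $\xi\sim N(0,\mathrm{Id})$, let
\[
\mathsf D_s[v]=\eta^{-1}\big(b_0(\hat X_s+\varrho\xi+\eta v)-b_0(\hat X_s+\varrho\xi)\big),\qquad \mathsf D_s[0]=0 .
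\]
Write this difference as an integral of $\nabla b_0\,v$ along a segment. A shift of length $\varrho^2$ changes $N(0,\varrho^2\mathrm{Id})$ by at most $\varrho$ in TV. So for unit vectors $a$,
\begin{equation}\label{fd}
\begin{gathered}
|\mathsf D_s[v]|\le L|v|,\qquad |\E_\xi\mathsf D_s[v]-\nabla b(\hat X_s)v|\le\varrho|v|,\\
\E_\xi(a\cdot\mathsf D_s[v])^2\le\E_\xi\big(a\cdot\nabla b_0(\hat X_s+\varrho\xi)v\big)^2+\varrho|v|^2 .
\end{gathered}
\end{equation}
For $N\in\{1,n\}$ take independent rules $\mu_0,\dots,\mu_p$ of level $N$. Starting from $v_0=r$, set
\[
w_q(t)=\int\kappa(t,s)v_q(s)\,\mu_q(ds),\qquad v_{q+1}(t)=\mathsf D_t[w_q(t)],\qquad T^N=\sum_{q=0}^p\int_Iv_q\,d\mu_q .
\]
In the difference $S^n-T^n$ we always take $\mu_0$ to be the rule used by $S^n$.

The values $\hat b$ cost $\lesssim n$ evaluations. After that, one copy of $S^N$, $\Delta^N$ or $T^N$ costs $\lesssim N$. The next result is proved in Section \ref{secLin}.

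\begin{theorem}\label{thmEst}
For $n\le N\le N_*:=4^pn$ we have
\begin{enumerate}
\item[i)] $\|\Delta^N\|\lesssim\sigma n/N$ and $\|S^N-S\|\lesssim\sqrt D/N$;
\item[ii)] $\|S^n-T^n-\E_W(S^n-T^n)\|\lesssim\sigma$;
\item[iii)] $\|T^1\|\lesssim\sigma n$ and $\|\E_W[T^1(T^1)^\top]\|\lesssim\sigma^2n$;
\item[iv)] $\|\E_W(T^1-T^n)\|\lesssim\varrho\sqrt D$.
\end{enumerate}
\end{theorem}

\subsection{Proofs of the upper bounds}

\begin{proof}[Proof of Theorem \ref{thmUnit}]
At stage $k\ge1$ draw one copy $a$ of $S^n-T^n$. Let $P=p^{C_1}$, with $C_1$ a large absolute constant. For each of the following estimators, draw a $\mathrm{Poisson}(\lambda)$ number of independent copies and divide them by $\lambda\sqrt{|I_k|}$:
\[
\begin{array}{c|ccc}
\text{estimator}&T^1&S^n-T^n-a&\Delta^N\ \ (N=n,2n,\dots,N_*/2)\\\hline
\lambda&Pn&P&Pn/N
\end{array}
\]
The expected cost is $\lesssim Pn$. Given the available data and $a$, the resulting vectors form a Poisson process with some intensity $\nu$. The means telescope, so by i) and iv),
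\[
\Big\|\int g\,d\nu-\frac{S-a}{\sqrt{|I_k|}}\Big\|\lesssim\sqrt D\,2^{-p}.
\]
By i)--iii), every vector satisfies $\|g\|\lesssim1/P$, and $\|\int gg^\top d\nu\|\lesssim1/P$. These implied constants do not depend on $C_1$.

Put $A^2=2p$ and discard vectors longer than $1/(2A^2)$. For large $C_1$, Markov's inequality shows that a given vector is discarded with probability at most $16^{-p}$. So discarding changes $\int g\,d\nu$ by at most $4^{-p}|\nu|$ in expectation. Likewise, the covariance hypothesis of Lemma \ref{lemGauss} fails with probability at most $16^{-p}$. Form $\Gamma$ as in \eqref{gauss} and set
\[
y_k=y_{k-1}+a+\sqrt{|I_k|}\,\Gamma .
\]
Averaged over the exact law of $(B,y_0,\dots,y_{k-1})$, the TV distance between this kernel and \eqref{stage} is $\lesssim D^22^{-p}$. These errors add over the $p$ stages. By Girsanov's theorem and Pinsker's inequality, the exact $y_p$ is within $\lesssim(D2^{-p})^{1/2}$ of $X_1$ in TV. The total is below $2^{-p/4}$ if $C_0$ is large.
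\end{proof}

\begin{proof}[Proof of Theorems \ref{thmFin} and \ref{thmInv}]
In this proof $b$ and $L$ are those of the Introduction. Take $p=\lceil C\log(D_0/\varepsilon)\rceil$. Gronwall's inequality gives $\|b(X_t)\|^2\le C(D_0+p)$ for $t\le T$. Choose $D\asymp D_0+p$, a power of eight, such that $|b(X_t)|^2\le D$ except with probability $e^{-p}$.

Cut $[0,T]$ into at most $C(1+T)p^{C_0}$ blocks of length $T_0\le\min(1,p^{-C_0}/L)$. Brownian scaling turns a block into a unit interval with drift $\sqrt{T_0}\,b(\sqrt{T_0}\,\cdot)$. Apply Theorem \ref{thmUnit} to each block, aborting if $|b|^2>D$ at its starting point. Summing errors and costs proves Theorem \ref{thmFin}.

Under Assumptions \ref{as}, start from $x=0$. We have $\langle z,b(z)\rangle\le-\frac K2|z|^2+C(1+|b(0)|^2)$. It\^o's formula therefore gives $\|X_t\|^2\le C(D_0+p)$ and $\E|X_t|^4\le CD_0^2$, uniformly in $t$. Eberle \cite{Ebe} proved that the semigroup of \eqref{sde} multiplies $W_1$ distances by at most $Ce^{-\lambda t}$, with $C,\lambda>0$ depending only on $L,K,\mathcal R$. By Lemma \ref{lemGir} below, one more unit of time turns a $W_1$ bound into a TV bound. So we may take $T=C\log(D_0/\varepsilon)$, which proves the TV claim.

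For $W_2$, replace the output by $0$ if its norm exceeds $R=CD_0/\varepsilon$. The same operation moves $\pi$ by at most $\varepsilon/2$ in $W_2$ and in TV. On the ball of radius $R$ we have $W_2\le2R\sqrt{\mathrm{TV}}$, so it suffices to run the algorithm with accuracy $(\varepsilon/4R)^2$.
\end{proof}

\section{The linearisation result}\label{secLin}

Let $\cF_t$ be generated by $(W_s)_{s\le t}$ and all the nodes. For $\ell\in\{1,\frac12,\frac14,\dots\}$, let $\cC_\ell$ be generated by $(W_s)_{s\in\ell\mathbb Z}$ and all the nodes. Every scale used below satisfies $\log(1/\ell)\lesssim1$.

We use three standard inequalities, valid for $p\ge\max(2,\log d)$. Martingale differences $d_j$, with values in a Hilbert space or in the operators from a Hilbert space to $\R^d$, satisfy \cite{RX}
\begin{equation}\label{mart}
\Big\|\sum_j d_j\Big\|^2\le Cp\sum_j\|d_j\|^2 .
\end{equation}
Let $\gamma_i$ be independent standard Gaussians. A Lipschitz vector- or matrix-valued function $F$ of another Gaussian sequence satisfies Pisier's inequality \cite{Pis}, and fixed $d\times d$ matrices $A_i$ satisfy the noncommutative Khintchine inequality \cite{LP}:
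\begin{equation}\label{pisier}
\|F-\E F\|\le\frac\pi2\Big\|\sum_i\gamma_i\partial_iF\Big\|,\qquad
\Big\|\sum_i\gamma_iA_i\Big\|^2\le Cp\sup_{|v|=1}\sum_i\big(|A_iv|^2+|A_i^\top v|^2\big).
\end{equation}

\subsection{Preliminary estimates}

Call a process $Y_t=x+W_t+\int_0^t\beta_s\,ds$ \emph{regular} if $\|\beta_s\|\lesssim\sqrt D$ and, for fixed nodes, $\beta_s$ is a function of $(W_u)_{u\le s}$ which is Lipschitz in the supremum norm with an absolute constant. Call it \emph{$h$-close} if
\[
\|(Y-X)_{s,t}\|\lesssim\sqrt D\,h\sqrt{t-s}.
\]

For a path $Z$ and $t\in I_i$ put $(\cK Z)_t=Z_{t_i,t}+(1-\alpha_t)Z_{I_{i-1}}$, that is, $\cK Z=\int\kappa(\cdot,s)\,dZ_s$. This operator is non-anticipating, and $\sup|(\cK Z)'|\le3\sup|Z'|$. Hence $X$ and $\hat X=X+\cK\int_0^\cdot(\hat b_s-b(X_s))ds$ are regular.

For any seminorm $[\,\cdot\,]$ and any concave nondecreasing $\omega\ge0$ we have
\begin{equation}\label{modulus}
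V=\cK\Big(Z+\int_0^\cdot\phi_s\,ds\Big),\quad [Z_{s,t}]\le\omega(t-s),\quad[\phi_s]\le L[V_s]\quad\Longrightarrow\quad[V_{s,t}]\lesssim\omega(t-s),
\end{equation}
provided $\sup_t[V_t]<\infty$. Indeed, $\sup[V_t]\le2\omega(1)+L\sup[V_t]$. The function $\omega(w)/w$ is nonincreasing, so the integral has modulus at most $\omega$, and $\cK$ multiplies the modulus by at most three on each $I_i$.

The next four lemmas are proved in the Appendix.

\begin{lemma}\label{lemGir}
Let $w$ be a Brownian motion on $[0,\theta]$. For $i=0,1$ let $Y^i=z^i+w_\theta+\int_0^\theta\beta^i_t(w)\,dt$, where $\beta^i$ is adapted and $(C/\theta)$-Lipschitz in the supremum norm. Put $\eta=|z^1-z^0|+\theta\sup|\beta^1-\beta^0|$. Then, for bounded $g$,
\[
|\E g(Y^1)-\E g(Y^0)|^2\le\big(e^{C'\eta^2/\theta}-1\big)\,\E g(Y^0)^2 .
\]
In particular, suppose that $(z,\beta)$ depends on a Hilbert space parameter $\zeta$, with $\eta\le\lambda|\zeta^1-\zeta^0|$. Then for bounded vector-valued $g$, wherever the derivatives exist,
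\begin{equation}\label{bessel}
\sum_i|\partial_{\zeta_i}\E g(Y^\zeta)|^2\le C'\lambda^2\theta^{-1}\,\E|g(Y^\zeta)|^2 .
\end{equation}
\end{lemma}

\begin{lemma}\label{lemInc}
For regular $Y$ and $u\le s\le t$,
\begin{align*}
\|\E[b(Y_t)-b(Y_s)\mid\cF_u]\|&\lesssim\sqrt D\int_s^t(v-u)^{-1/2}dv,\\
\|\E[b(X_t)-b(X_s)\mid\cC_\ell]\|&\lesssim\sqrt D\int_s^t\operatorname{dist}(v,\ell\mathbb Z)^{-1/2}dv .
\end{align*}
\end{lemma}

\begin{lemma}\label{lemAvg}
Let $Z_s$ be $\cF_{s+\ell}$-measurable. Suppose that $\|Z_s\|\le a/\sqrt\ell$, and that $\|\E[Z_s\mid\cF_u]\|\le a/\sqrt{s-u}$ for $u\in\ell\mathbb Z\cap[0,s)$. Then for deterministic $c\in L^2[0,1]$,
\[
\Big\|\int_0^1c_sZ_s\,ds\Big\|\lesssim a\,\|c\|_{L^2}.
\]
This holds for vectors, and for matrices in either the operator or the Frobenius norm.
\end{lemma}

\begin{lemma}\label{lemRes}
We have $\|\int_0^1r_sr_s^\top ds\|\lesssim D/n^2=n$, and $\hat X$ is $(1/n)$-close.
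\end{lemma}

\subsection{The quadrature error}

Fix a rule of level $N\ge n$, and put $h=1/N$ and $\delta=\sqrt D\,h^{3/2}$. Define
\[
e_j=\int_{\text{cell }j}\big(b(X_{\tau_j})-b(X_s)\big)ds,\qquad
M_t=\sum_{\text{cells ending by time }t}e_j,\qquad \bar M_t=\frac1h\int_{t-h}^tM_s\,ds .
\]
Given $W$, the $e_j$ are independent and centred, and $\|e_j\|\lesssim\sqrt D\,h_j^{3/2}$. So \eqref{mart} gives
\begin{equation}\label{Mbounds}
\|M_t-\bar M_t\|\lesssim\delta,\qquad\|\bar M_{s,t}\|\lesssim\sqrt D\,h\sqrt{t-s}.
\end{equation}

The next lemma splits the error according to the scale of the Brownian fluctuations that cause it. The second bound in \eqref{Ml} says that each part is small in every prescribed direction.

\begin{lemma}\label{lemM}
We can write $\bar M=\E[\bar M\mid\cC_1]+\sum_\ell M^\ell$, summing over dyadic $\ell\in[h,1]$, where $\|\E[\bar M_t\mid\cC_1]\|\lesssim\delta$ and, for every $\cC_\ell$-measurable matrix $A$,
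\begin{equation}\label{Ml}
\|M^\ell_{s,t}\|\lesssim\delta\Big(1+\sqrt{(t-s)/\ell}\Big),\qquad\|AM^\ell_{s,t}\|\lesssim\|A\|_{F,2p}\sqrt{h(t-s)} .
\end{equation}
Here $\|A\|_{F,2p}$ is the $L^{2p}$ norm of the Frobenius norm.
\end{lemma}

\begin{proof}
Take $M^h=\bar M-\E[\bar M\mid\cC_h]$, and $M^\ell=\E[\bar M\mid\cC_{\ell/2}]-\E[\bar M\mid\cC_\ell]$ for $\ell>h$. If cell $j$ is at distance $l_j$ from $\ell\mathbb Z$, Lemma \ref{lemInc} gives
\[
\|\E[e_j\mid\cC_\ell]\|^2\lesssim\delta^2h_j/(l_j+h).
\]
These variables are again independent and centred given $W$. Over the cells ending in $[s,t]$, the sum of $h_j/(l_j+h)$ is $\lesssim1+(t-s)/\ell$. With \eqref{mart} and \eqref{Mbounds}, this proves all assertions except the last one.

Let $\mathcal D$ be the derivative with respect to $W$ in Cameron--Martin directions. The operators $\mathcal De_j$ have norm at most $Ch_j$ and are independent and centred given $W$. By \eqref{mart}, $\|\mathcal D\bar M_{s,t}\|\lesssim\sqrt{h(t-s)}$. Given $\cC_\ell$, the remaining randomness consists of Gaussian bridges, so Pisier's inequality gives
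\[
\big\|A\big(\bar M_{s,t}-\E[\bar M_{s,t}\mid\cC_\ell]\big)\big\|\lesssim\|A\,\mathcal D\bar M_{s,t}\|_F\lesssim\|A\|_{F,2p}\sqrt{h(t-s)} .
\]
Conditioning further on $\cC_{\ell/2}$ does not increase the left side.
\end{proof}

\subsection{Two estimates for the integrated Jacobian}

Write $H^Y_t=\int_0^t\nabla b(Y_s)\,ds$.

\begin{lemma}\label{lemOp}
If $Y$ is regular, then $\|H^Y_{s,t}-\E[H^Y_{s,t}\mid\cC_\ell]\|\lesssim\sqrt{\ell(t-s)}$.
\end{lemma}

\begin{proof}
Let $Z_s=\nabla b(Y_s)-\E[\nabla b(Y_s)\mid\cC_\ell]$. It is bounded and $\cF_{s+\ell}$-measurable. For $u\in\ell\mathbb Z\cap[0,s)$, conditioning on $\cF_u$ commutes with conditioning on $\cC_\ell$. Hence
\[
\E[Z_s\mid\cF_u]=F-\E[F\mid\cC_\ell],\qquad F=\E[\nabla b(Y_s)\mid\cF_u].
\]
Given $\cC_\ell$, the matrix $F$ is a function of the bridges before time $u$. A Cameron--Martin shift of norm $\eta$ of these bridges moves $W$ by at most $\sqrt\ell\,\eta$ in the supremum norm. It therefore changes $Y_u$ and the subsequent drift by at most $C\sqrt\ell\,\eta$.

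Apply \eqref{bessel} with $\lambda=C\sqrt\ell$ to $g=\nabla b\,v$ and $g=\nabla b^\top v$, for unit vectors $v$. Then \eqref{pisier} gives $\|\E[Z_s\mid\cF_u]\|\lesssim\sqrt{\ell/(s-u)}$, and Lemma \ref{lemAvg} concludes the proof.
\end{proof}

\begin{lemma}\label{lemFrob}
If $Y$ is regular and $h$-close, then $\|(H^Y-H^X)_{s,t}\|_F\lesssim\sqrt D\,h\sqrt{t-s}$.
\end{lemma}

\begin{proof}
Let $J^Y(t,u)$ solve $\partial_tJ=\nabla b(Y_t)J$ with $J(u,u)=\mathrm{Id}$. Fix $u<s$ and put $A^Y=\E[\nabla b(Y_s)J^Y(s,u)\mid\cF_u]$. We first show that
\begin{equation}\label{AYAX}
\|A^Y-A^X\|_F\lesssim\sqrt D\,h/\sqrt{s-u}.
\end{equation}
For an adapted path $\gamma$ on $[u,s]$, let $\Xi$ solve $d\Xi_t=b(\Xi_t+\gamma_t)dt+dW_t$ with $\Xi_u=X_u$, and put $A(\gamma)=A^{\Xi+\gamma}$. Then $A(0)=A^X$, and $A(\gamma)=A^Y$ for
\[
\gamma_t=Y_t-X_t-\int_u^t\big(b(Y_v)-b(X_v)\big)dv .
\]
This path satisfies $\|\gamma_u\|\lesssim\sqrt D\,h$ and $\|\gamma_{v,t}\|\lesssim\sqrt D\,h\sqrt{t-v}$. Since $\nabla b$ is $\varrho^{-1}$-Lipschitz, we may replace $\gamma$, with negligible error, by its step approximation on the dyadic partition of $[u,s]$ of depth $20p$. This approximation is
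\[
\gamma_u\mathbf 1_{[u,s]}+\sum_v\gamma_{v-w,v}\mathbf 1_{[v,v+w)} .
\]
Here $v$ runs over the interior partition points, $w=w(v)$ is the mesh at which $v$ first appears, and intervals ending at $s$ include $s$.

Add these terms one at a time, in increasing order of $v$. Two consecutive sums $\gamma'$ and $\gamma''=\gamma'+g\mathbf 1_{[v,v+w)}$ agree before $v$, and both are entirely $\cF_v$-measurable. Condition on $\cF_v$. Let $U'_t(z)$ be the expectation of $b(\Xi_s+\gamma'_s)$ under the $\gamma'$-dynamics started from $z$ at time $t$, and define $U''_t$ similarly. Their gradients are bounded by a constant. Moreover,
\[
A(\gamma'')-A(\gamma')=\E\big[(\nabla U''_v-\nabla U'_v)(\Xi_v)\,J(v,u)\mid\cF_u\big].
\]
By It\^o's formula, with $\E''_z$ referring to the $\gamma''$-dynamics started from $z$ at time $v$,
\[
(U''_v-U'_v)(z)=\E''_z\psi_s(\Xi_s)+\int_v^{v+w}\E''_z\big[\nabla U'_t(\Xi_t)\psi_t(\Xi_t)\big]dt,\qquad\psi_t=b(\cdot+\gamma''_t)-b(\cdot+\gamma'_t).
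\]
We have $|\psi_t|\le|g|$, and $\psi_s=0$ unless $v+w=s$. Applying \eqref{bessel} with parameter $z$ gives
\[
\|A(\gamma'')-A(\gamma')\|_F\le C\|g\|\big(\sqrt w+\mathbf 1_{\{v+w=s\}}/\sqrt w\big).
\]
The term $\gamma_u$ contributes $\lesssim\sqrt D\,h/\sqrt{s-u}$. For the others $\|g\|\lesssim\sqrt D\,h\sqrt w$, so each dyadic level contributes $\lesssim\sqrt D\,h$. This proves \eqref{AYAX}.

Now put $Q_t=J^Y(t,0)-J^X(t,0)$ and $\bar Q=\sup_t\|Q_t\|_F$. We have $\|Q'_s\|_F\le C\sqrt d$ and
\[
\E[Q'_s\mid\cF_u]=(A^Y-A^X)J^Y(u,0)+A^XQ_u,
\]
where $A^X$ has operator norm at most $2L$. Lemma \ref{lemAvg} with $\ell=h^2$ gives $\|Q_{s,t}\|_F\lesssim(\sqrt D\,h+L\bar Q)\sqrt{t-s}$. Since $L\le p^{-C_0}$, the term $L\bar Q$ can be absorbed. Finally,
\[
d(H^Y-H^X)_t=\big(dQ_t-\nabla b(X_t)Q_t\,dt\big)J^Y(t,0)^{-1}.
\]
The last factor is bounded and Lipschitz in $t$, so integration by parts finishes the proof.
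\end{proof}

\subsection{Stability of the linear response}

For an $L$-Lipschitz matrix path $H$ and a vector path $Z$ with $Z_0=0$, define $V=V[H,Z]$ and $\Lambda[H,Z]$ by
\[
V=\cK\Big(Z+\int_0^\cdot dH_s\,V_s\Big),\qquad\Lambda[H,Z]=\int_IdH_s\,V_s .
\]
Both are linear in $Z$, and
\begin{equation}\label{Lam}
\|\Lambda[H,Z]\|\lesssim\sigma^2\sup_t\|Z_t\| .
\end{equation}

\begin{theorem}\label{thmLin}
If $Y$ is regular and $h$-close, then
\[
\|\Lambda[H^Y,M]-\Lambda[H^X,M]\|\lesssim\sigma\sqrt D\,h^{3/2}.
\]
\end{theorem}

\begin{proof}
By \eqref{Mbounds}, Lemma \ref{lemM} and \eqref{Lam}, it suffices to treat each $M^\ell$ in place of $M$. Let $\bar H^Y=\E[H^Y\mid\cC_\ell]$ and $\bar H^X=\E[H^X\mid\cC_\ell]$. We compare $\Lambda[H,M^\ell]$ with $\Lambda[\tilde H,M^\ell]$ for the three pairs
\[
(H,\tilde H)=(H^Y,\bar H^Y),\quad(H^X,\bar H^X),\quad(\bar H^Y,\bar H^X).
\]
Put $E=H-\tilde H$ and $V=V[\tilde H,M^\ell]$.

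The path $V$ satisfies both bounds in \eqref{Ml}. This follows from \eqref{modulus}. For the second bound use the seminorm $[Z]=\sup_A\|AZ\|/\|A\|_{F,2p}$, over $\cC_\ell$-measurable $A$, and note that $\tilde H$ is $\cC_\ell$-measurable.

With $Z=\int_0^\cdot dE\,V$ we have $V[H,M^\ell]-V=V[H,Z]$, and so
\[
\Lambda[H,M^\ell]-\Lambda[\tilde H,M^\ell]=Z_I+\Lambda[H,Z].
\]
It remains to prove $\|Z_{s,t}\|\lesssim\delta\sqrt{t-s}$. Bisect $[s,t]$ until the mesh is at most $h$. In the notation of the preceding proof,
\[
Z_{s,t}=E_{s,t}V_s+\sum_vE_{v,v+w}V_{v-w,v}+R .
\]
The first bound in \eqref{Ml} gives $\|R\|\lesssim\delta(t-s)$. There are $\lesssim1$ levels, so it is enough to show
\begin{equation}\label{young}
\|E_{s,t}V_s\|\lesssim\delta\sqrt{t-s},\qquad\|E_{v,v+w}V_{v-w,v}\|\lesssim\delta w .
\end{equation}
For the first two pairs, Lemma \ref{lemOp} gives $\|E_{v,v+w}\|\lesssim\min(w,\sqrt{\ell w})$, and \eqref{young} follows from the first bound in \eqref{Ml}. For the third pair, $E$ is $\cC_\ell$-measurable and Lemma \ref{lemFrob} gives $\|E_{v,v+w}\|_{F,2p}\lesssim\sqrt D\,h\sqrt w$. Then \eqref{young} follows from the second bound in \eqref{Ml}.
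\end{proof}

\subsection{Proof of Theorem \ref{thmEst}}

Here $O(a)$ denotes a random vector with $\|\cdot\|\lesssim a$. Put $\delta_N=n/N=h\sqrt{D/n}$. For $n\le N\le2N_*$, both $\delta$ and $\varrho\sqrt D$ are $\lesssim\delta_N$. In particular, $b$ and $b_0$ may be interchanged within the errors below.

\paragraph{The nonlinear estimators.} We claim that
\begin{equation}\label{expansion}
S^N=S+M_I+\Lambda[H^X,M]+O(\sigma\delta_N).
\end{equation}
For $\theta\in[0,1]$ define $Y^\theta$ by
\[
Y^\theta-X=\cK\Big(\theta\bar M+\int_0^\cdot\big(b(Y^\theta_s)-b(X_s)\big)ds\Big).
\]
The derivative $\bar M'_t=M_{t-h,t}/h$ involves cells of total length at most $2h$, so $Y^\theta$ is regular. It is $h$-close by \eqref{Mbounds} and \eqref{modulus}. Also $\partial_\theta Y^\theta=V[H^{Y^\theta},\bar M]$. Write $Y=Y^1$ and $\phi_s=b(Y_s)-b(X_s)$. Theorem \ref{thmLin} gives
\begin{equation}\label{phi}
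\int_I\phi_s\,ds=\int_0^1\Lambda[H^{Y^\theta},\bar M]\,d\theta=\Lambda[H^X,M]+O(\sigma\delta).
\end{equation}

On cell $j$ the path $Y$ depends only on $W$ and the earlier nodes. Given $W$, the variables
\[
f_j=h_j\phi_{\tau_j}-\int_{\text{cell }j}\phi_s\,ds
\]
are therefore martingale differences, and $\|f_j\|\lesssim h_j\sqrt D\,h$. Their sum over consecutive cells of total length $w$ is $O(\delta\sqrt w)$.

Subtract the equations for $X^N$ and $Y$ at a node $\tau_i$. The kernel $\kappa(\tau_i,\cdot)$ is constant on each earlier cell. The incomplete cell contributes $O(\delta_N)$, because $\|\hat b_s-b(X_s)\|\lesssim\sqrt{D/n}$. We obtain
\[
X^N_{\tau_i}-Y_{\tau_i}=\sum_{j<i}h_j\kappa(\tau_i,\tau_j)\big(b(X^N_{\tau_j})-b(Y_{\tau_j})\big)+O(\delta_N).
\]
As $L\le1/2$, this gives $X^N_{\tau_i}-Y_{\tau_i}=O(\delta_N)$. Hence $S^N=S+M_I+\int_I\phi_s\,ds+O(\sigma\delta_N)$, and \eqref{phi} proves \eqref{expansion}.

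At the endpoints of level-$N$ cells, the process $M$ of the level-$2N$ rule is exactly the average of those of its two halves. At other times the discrepancy is $O(\delta)$. By linearity and \eqref{Lam}, the leading terms of \eqref{expansion} cancel in $\Delta^N$. Both parts of i) follow.

\paragraph{The linear estimators.} Let $\hat H=H^{\hat X}$, $R_t=\int_0^tr_s\,ds$ and $R^0_t=\int_{[0,t)}r\,d\mu_0$. By \eqref{fd}, averaging over $\mu_1,\dots,\mu_p$ and the Gaussian variables in $\mathsf D$ turns the recursion for $T^N$ into the Neumann series of $\Lambda[\hat H,R^0]$. The error from \eqref{fd}, and from truncation after $p$ terms, is $O(\varrho\sqrt D)$. Averaging also over $\mu_0$ gives
\[
\E_WT^N=R_I+\Lambda[\hat H,R]+O(\varrho\sqrt D),\qquad N\in\{1,n\},
\]
which proves iv).

Now take $N=n$, so that $\delta=\delta_n=1$, and let $M$ belong to $\mu_0$. On each cell, the increment of $R^0-R-M$ is the centred quadrature error of the function $b_0(\hat X)-b(X)$. By Lemma \ref{lemRes} this function is $O(\sqrt D\,h)$. So \eqref{mart} gives
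\[
(R^0-R-M)_t=O(1),\qquad(R^0-R-M)_I=O(\sigma).
\]
Lemma \ref{lemRes} also gives $R_t=O(\sqrt D\,h)$. Hence $w_0(t)=O(\sqrt D\,h)$, and $w_q(t)=O(L^q\sqrt D\,h)$.

Given $W$ and $w_q$, the next quadrature is a sum of independent terms. Over cells of total length $w$ it differs from its conditional mean by $O(\sqrt{hw}\,\sqrt D\,h)=O(\sqrt w)$. By induction, each $w_q(t)$ is within $O(1)$ of the corresponding Neumann iterate of $w_0$. Consequently
\begin{align*}
T^n&=R^0_I+\Lambda[\hat H,R^0]+O(\sigma)\\
&=R_I+\Lambda[\hat H,R]+M_I+\Lambda[\hat H,M]+O(\sigma).
\end{align*}
Subtract this from \eqref{expansion} and apply Theorem \ref{thmLin} to $\hat X$. We find that $S^n-T^n$ is a function of $W$ plus $O(\sigma)$, which is ii).

The first bound in iii) follows from $\|r_s\|\lesssim\sqrt{D/n}=n$. For the second, put $[Z]^2=\sup_{|a|=1}\E_W(a\cdot Z)^2$, and let $\chi^2$ be the operator norm of $\int_0^1rr^\top ds$. For the rule of level one, $[\int_{I_i}c\,r\,d\mu_0]\le\sqrt{|I_i|}\,\chi$ whenever $c$ is a deterministic function with $|c|\le1$. Thus $[w_0(t)]\le2\chi$. By \eqref{fd},
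\[
[\mathsf D_t[w_q(t)]]^2\le(L^2+\varrho d)[w_q(t)]^2\le[w_q(t)]^2 .
\]
Induction gives $[v_q(t)]\le2\chi$ for $q\ge1$, and so $[T^1]\lesssim\sigma\chi$. Lemma \ref{lemRes} finishes the proof. \qed

\section{Lower bounds}

\begin{proof}[Proof of Theorem \ref{thmLow} a)]
We use Bakhvalov's random-sign argument (see \cite{Nov}), with the radius of a Brownian motion serving as the variable of integration. Split $[\sqrt d/4,\sqrt d/2]$ into $m=\lfloor c_0d^{1/3}\rfloor$ intervals of length $w$. Let $\phi_j$ be the distance to the complement of the $j$th interval. For independent uniform signs $s_j$ and $(z,y)\in\R^{d-1}\times\R$, put
\[
b(z,y)=\Big(0,\ \sum_js_j\phi_j(|z|)\Big).
\]
This drift is $1$-Lipschitz. For fixed signs, the last coordinate of $X_1$ has variance at most $2$ by the Gaussian Poincar\'e inequality. Its mean is $\sum_js_jc_j$, where $c_j=\E\int_0^1\phi_j(|W'_t|)dt$ and $W'$ is a Brownian motion in $\R^{d-1}$.

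The same integral over $[0,\infty)$ equals $\frac2{d-3}\int\phi_j(u)u\,du$, and the part over $[1,\infty)$ is exponentially small in $d$. Hence $c_j\asymp w^2/\sqrt d\asymp\sqrt d/m^2$.

Each evaluation reveals at most one sign. At cost at most $m/8$, half of the signs remain unseen with probability at least $3/4$. On this event the mean has conditional standard deviation of order $c_0^{-3/2}$. By the Berry--Esseen theorem, for small $c_0$ and large $d$, the last coordinate of the output is then within $10$ of the mean with conditional probability at most $1/10$. The overall probability is thus at most $0.35$. For the true law it is at least $0.98$. Some choice of signs therefore gives a TV error above $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmLow} b)]
Suppose that an algorithm performs the task at cost at most $n/2$, for an integer $1\le n\le d^{1/3}$. We show that $n\ge cd^{1/3}$. The drift will hide a constant vector behind noise lying in an unknown subspace.

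\emph{The drift.} Put $q=\lfloor(d-1)/3\rfloor$, $m=d-2q-1$ and $\omega^2=1024n$. For $z\in\R^m$ let
\[
\psi(z)=m^{-1/2}(\cos\omega z_i,\sin\omega z_i)_{i\le m}.
\]
This is a unit vector, and $\psi$ is $\omega/\sqrt m$-Lipschitz. Let $\mathcal A:\R^{2m\times2m}\to\R^q$ have independent standard Gaussian entries, and let $U$ be an independent Haar orthogonal matrix of size $2q+1$. Write elements of $\R\times\R^q\times\R^q$ as $u=(u_0,u_+,u_-)$, and set
\[
v(z)=\Big(\gamma\sqrt q,\ \frac\gamma\omega\mathcal A\big(\psi(z)\psi(z)^\top\big),\ 0\Big),\qquad b(z,y)=\tfrac12\big(-z,\ -y+Uv(z)\big).
\]
A net argument shows that, with probability at least $1-e^{-q}$, $|\mathcal A(a\tilde a^\top)|\le C\sqrt q$ for all unit vectors $a,\tilde a$. On this event, for a small absolute $\gamma$, the map $v$ is $\frac12$-Lipschitz and $|v|\le\sqrt q$. Then $b$ belongs to the class in b).

\emph{The target.} The $y$-marginal of $\pi$ is the law of $U(\xi+Z)$, where $Z=\frac12\int_0^\infty e^{-s/2}v(z_s)ds$. Here $z_s$ is a stationary Ornstein--Uhlenbeck process and $\xi$ is an independent standard Gaussian vector. We have
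\[
\E\langle\psi(z_s),\psi(z_t)\rangle^2\le\exp\big(-2\omega^2(1-e^{-|t-s|/2})\big)+1/m .
\]
For independent exponential times of rate $\frac12$, the variable $1-e^{-|t-s|/2}$ is uniform. So the test function $Q(u)=|u_+|^2-|u_-|^2$ satisfies
\[
\E Q(\xi+Z)=\E|Z_+|^2\le\frac{\gamma^2q}{\omega^2}\Big(\frac1{2\omega^2}+\frac1m\Big)\le\frac{\gamma^2q}{\omega^4}.
\]

Stop the algorithm after $d^2$ evaluations, and replace the $y$-part $\hat y$ of its output by $0$ if $|\hat y|^2>9q$. On the class, its TV error remains at most $C/d$. Averaged over $\mathcal A$ and $U$, its number of evaluations $N$ has $\E N\le n$. With $u=U^{-1}\hat y$ we obtain
\begin{equation}\label{lowUp}
\E Q(u)\le\gamma^2q/\omega^4+C,\qquad\mathbb P(u_0\ge\gamma\sqrt q/2)=1-o(1).
\end{equation}

\emph{The output.} Let $z_1,\dots,z_N$ be the $z$-parts of the queries, and $F=\operatorname{span}\{v(z_i)\}$. Given $\mathcal A$, the random seed and the answers, $U$ is uniform among the orthogonal maps with the observed values on $F$. This follows by induction over the queries. Hence $u=f+\rho\theta$, where $f\in F$ and $\rho^2\le9q$ are conditionally fixed, and $\theta$ is uniform on the unit sphere of $F^\perp$. The trace of $Q$ on $F^\perp$ is at least $-N$, and $\dim F^\perp\ge q$. Therefore
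\begin{equation}\label{lowDown}
\E Q(u)\ge\E|f_+|^2-9n,\qquad\E(u_0-f_0)^2\le9 .
\end{equation}

Write $f=\sum w_iv(z_i)$ and $B=\sum w_i\psi(z_i)\psi(z_i)^\top$. Then $f_0=\gamma\sqrt q\operatorname{tr}B$ and $f_+=(\gamma/\omega)\mathcal A(B)$. Since $B$ has rank at most $N$, its Frobenius norm is at least $|\operatorname{tr}B|/\sqrt N$. This is the inequality behind the quadrature lower bounds of \cite{Vyb}.

Orthonormalise the first $4n$ matrices $\psi(z_i)\psi(z_i)^\top$ as they arrive, adding new directions when necessary. Each new direction depends on $\mathcal A$ only through its values on the earlier ones. So their images under $\mathcal A$ are independent standard Gaussian vectors. With probability $1-o(1)$, the resulting $q\times4n$ matrix has smallest singular value at least $\sqrt q/2$.

Also $\mathbb P(N\le4n)\ge3/4$, and $f_0\ge\gamma\sqrt q/4$ with probability $1-o(1)$. Thus $|f_+|^2\ge\gamma^2q/(256\omega^2n)$ with probability at least $1/2$, which gives $\E|f_+|^2\ge2\gamma^2q/\omega^4$. Now \eqref{lowUp} and \eqref{lowDown} yield
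\[
\gamma^2q/(1024n)^2\le9n+C,
\]
and so $n\ge cd^{1/3}$.
\end{proof}

\section{Further possible extensions}

We have not optimised the logarithmic factors or the dependence on $L,K,\mathcal R$. Our cost bounds hold in expectation, because very fine levels are used with small probability. We do not know whether the same bounds can hold on every run, or with $\varepsilon=0$.

Theorem \ref{thmLow} concerns algorithms that see only values of $b$. Access to the full Jacobian would reveal the hidden subspace in part b). That model, inaccurate drifts as in \cite{MMS}, and multiplicative noise are not covered here.

\section{Appendix: Proofs of lemmas from Section \ref{secLin}}

\subsection{Proof of Lemma \ref{lemGir}}

Let $k$ solve $k'_t=(z^1-z^0)/\theta+\beta^1_t(w)-\beta^0_t(w+k)$ with $k_0=0$. It is adapted, $|k'|\le C\eta/\theta$ by Gronwall's inequality, and $Y^0(w+k)=Y^1(w)$. By Girsanov's theorem, the $\chi^2$ divergence of the law of $w+k$ from Wiener measure is at most $e^{C'\eta^2/\theta}-1$. The Cauchy--Schwarz inequality gives the first claim. For scalar $g$, letting $\zeta^1\to\zeta^0$ bounds the squared norm of the gradient. Summing over the components of $g$ gives \eqref{bessel}. \qed

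\subsection{Proof of Lemma \ref{lemInc}}

Let $Y^0$ be as in Lemma \ref{lemGir}. Varying $z$ with $\beta$ fixed gives $|\E\partial_ig(Y^0)|^2\le C\theta^{-1}\E g(Y^0)^2$. Take $g=a\cdot\partial_ib$ with $|a|=1$ and sum over $i$. Since $\sum_i(a\cdot\partial_ib)^2\le1$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{lap}
|\E\,\Delta b(Y^0)|\le C\sqrt{d/\theta}.
\end{equation}
Apply It\^o's formula to $b(Y_v)$, and use \eqref{lap} on $[u,v]$, conditionally on $\cF_u$. This proves the first bound.

For the second, condition on $\cC_\ell$. Then $dW_t=\frac{W_{t^+}-W_t}{t^+-t}dt+dw_t$, where $t^+$ is the next point of $\ell\mathbb Z$ and $w$ is a Brownian motion. Let $\theta=\frac12\operatorname{dist}(v,\ell\mathbb Z)$. On $[v-\theta,v]$, the resulting drift of $X$ is $(C/\theta)$-Lipschitz in $w$ and has norm $\lesssim\sqrt{D/\theta}$. It\^o's formula and \eqref{lap} apply as before. \qed

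\subsection{Proof of Lemma \ref{lemAvg}}

For dyadic $\theta\in[\ell,1]$ put $s_\theta=(\theta\lfloor s/\theta\rfloor-\theta)_+$ and $Z^\theta_s=\E[Z_s\mid\cF_{s_\theta}]$. Put also $Z^{\ell/2}=Z$. Then
\[
Z_s=\E[Z_s\mid\cF_0]+\sum_\theta\big(Z^{\theta/2}_s-Z^\theta_s\big).
\]
The first term has norm at most $a/\sqrt{\max(s,\ell)}$, and the Cauchy--Schwarz inequality handles it.

The term with index $\theta$ has norm at most $Ca/\sqrt\theta$. It is $\cF_{s+\theta}$-measurable and centred given $\cF_{s_\theta}$. Integrate it against $c$ over the intervals $[j\theta,(j+1)\theta)$. Each integral has norm at most $Ca$ times the $L^2$ norm of $c$ on that interval. For $j$ in a fixed residue class modulo four, the integrals are martingale differences. Apply \eqref{mart} and sum over the $\lesssim1$ values of $\theta$. \qed

\subsection{Proof of Lemma \ref{lemRes}}

Put $h=1/n$ and fix nodes $\tau_j$ of level $n$. Let $Z_s=r_{\tau_j}$ on cell $j$. Then $\|Z_s\|\lesssim\sqrt{Dh}$. By Lemma \ref{lemInc}, the hypotheses of Lemma \ref{lemAvg} hold with $\ell=h$ and $a\lesssim\sqrt D\,h$. So for every deterministic unit vector $(c_j)$,
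\[
\Big\|\sum_jc_j\sqrt{h_j}\,r_{\tau_j}\Big\|\lesssim\sqrt D\,h=\sqrt n .
\]
The Euclidean norm of this sum is a $C$-Lipschitz function of $W$, because $\sum|c_j|\sqrt{h_j}\le1$. The unit sphere of coefficients has a $\frac12$-net with at most $5^{(p+1)n}$ points. Gaussian concentration and a union bound show that the supremum over $(c_j)$ also has norm $\lesssim\sqrt n$. In other words, $\|\sum_jh_jr_{\tau_j}r_{\tau_j}^\top\|\lesssim n$. Averaging over the nodes proves the first claim.

It follows by the Cauchy--Schwarz inequality that $\|\int_s^tr_v\,dv\|\lesssim\sqrt D\,h\sqrt{t-s}$. Finally,
\[
\hat X-X=\cK\int_0^\cdot\big(-r_s+(b_0-b)(\hat X_s)+b(\hat X_s)-b(X_s)\big)ds,
\]
and \eqref{modulus} gives the second claim. \qed

\end{document}
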